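\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\bA}{\mathbf A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}
\newtheorem*{Notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Maximal regularity for contraction semigroups]
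{Maximal regularity for contraction semigroups on $L^p$ and their stochastic convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Maximal regularity, contraction semigroup, $H^\infty$-calculus, $R$-sectoriality, stochastic convolution, Poisson random measure}

\begin{abstract}
We prove that the negative generator of every contraction semigroup on a closed subspace of $L^p$, $1<p<\infty$, has a bounded $H^\infty$-calculus. No positivity is assumed. Hence semigroups that are contractive on a sector have maximal regularity, for the deterministic equation and, if $p>2$, for Wiener and L\'evy noise. For every $p\neq2$ we construct a bounded analytic semigroup on $L^p$ that is contractive for real times and does not have maximal regularity.
\end{abstract}

\maketitle

\section{Introduction}

This article settles the question whether contractivity of a semigroup on $L^p$ implies maximal regularity. Let $E$ be a closed subspace of an $L^p$-space, $1<p<\infty$, and let $-A$ generate an analytic semigroup on $E$. The equation we have in mind is
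\begin{equation}\label{eq:spde}
\left\{\begin{aligned}
du(t)+Au(t)\,dt&=f(t)\,dt+\int_S\xi(t,z)\,\tilde\eta(dz,dt),\\
u(0)&=0,
\end{aligned}\right.
\end{equation}
with a compensated Poisson random measure $\tilde\eta$. Its mild solution is
\[
u(t)=\int_0^te^{-(t-s)A}f(s)\,ds+\int_0^t\int_Se^{-(t-s)A}\xi(s,z)\,\tilde\eta(dz,ds).
\]
Brze\'zniak and Hausenblas \cite{BH}, building on Da Prato and Lunardi \cite{DPL}, proved maximal regularity of the second term for every analytic semigroup, with regularity measured in the real interpolation spaces $D_A(\vartheta,q)$. For differential operators these are Besov spaces. Estimates in the Sobolev type spaces $D(A)$ and $D(A^{1/2})$ require more of $A$, and the standard hypothesis for them is a bounded $H^\infty$-calculus. The property that is easy to test, by integrating $Au$ against $|u|^{p-2}\bar u$, is contractivity. For $p\ne2$ it has been known to yield the calculus only in the presence of further structure, such as positivity.

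Suppose that $\|e^{-zA}\|\le1$ for $|\arg z|\le\beta$, where $0\le\beta<\pi/2$. We prove from this assumption alone that
\begin{equation}\label{eq:intro}
\boxed{\ \|m(A)\|\le C\sup_{|\arg z|<\theta}|m(z)|\qquad\text{for }\ \frac\pi2-\beta<\theta<\pi.\ }
\end{equation}
When $\beta>0$, this gives maximal regularity for \eqref{eq:spde}. When $\beta=0$ and $p\neq2$, we show that maximal regularity can fail even though the semigroup is bounded and analytic.

\begin{Notation}
Scalars are complex, and $(\cO,\mu)$ is a $\sigma$-finite measure space. We write $|\cdot|$ for the Euclidean norm of $\C^N$ and $\|\cdot\|_p$ for the norm of $L^p(\cO;\C^N)$. For $0<\theta<\pi$ let $\Sigma_\theta=\{z\ne0:|\arg z|<\theta\}$. The space $H_0^\infty(\Sigma_\theta)$ consists of the holomorphic functions on $\Sigma_\theta$ that are $O(\min(|z|^\eps,|z|^{-\eps}))$ for some $\eps>0$. The facts on $R$-boundedness and functional calculus that we use are stated in Appendix~\ref{app:A}.
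\end{Notation}

\section{Main results}

Let $1<p<\infty$, let $E$ be a closed subspace of $L^p(\cO,\mu)$, and let $A$ be a linear operator in $E$. For $0\le\beta<\pi/2$ we consider the following condition.
\begin{itemize}
\item[$(C_\beta)$] For every $\phi\in[-\beta,\beta]$ the operator $-e^{i\phi}A$ generates a $C_0$-semigroup of contractions on $E$.
\end{itemize}
Thus $(C_0)$ says that $(e^{-tA})_{t\ge0}$ is a contraction semigroup. For $\beta>0$ the condition says that this semigroup is analytic and contractive on $\Sigma_\beta$.

Let $(S,\mathcal S,\nu)$ be a $\sigma$-finite measure space. Let $\tilde\eta$ be a compensated Poisson random measure with compensator $\nu(dz)\,dt$ over a filtered probability space $(\Omega,\mathcal F,(\mathcal F_t),\mathbb P)$. A process $\xi$ is called \emph{simple} if it is a finite sum of terms $1_{(a,b]}(t)1_\Gamma(\omega)1_B(z)x$ with $\Gamma\in\mathcal F_a$, $\nu(B)<\infty$ and $x\in D(A)$. We put
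\[
SC(\xi)(t)=\int_0^t\int_Se^{-(t-s)A}\xi(s,z)\,\tilde\eta(dz,ds),\qquad
[x]^p=\int_0^\infty\|A^{1/2}e^{-tA}x\|_p^p\,dt .
\]
For a bounded analytic semigroup and $p>2$, the quantity $\|x\|_p+[x]$ is an equivalent norm on $D_A(\frac12-\frac1p,p)$, see \cite[Chapter 6]{Haa}.

\begin{theorem}\label{th:main}
Assume $(C_\beta)$ for some $\beta>0$.

{\rm(a)} For every $r\in(1,\infty)$ there is a constant $C$ such that, for $f\in L^r(\R_+;D(A))$,
\begin{equation}\label{eq:dmr}
\int_0^\infty\Big\|A\int_0^te^{-(t-s)A}f(s)\,ds\Big\|_p^r\,dt\le C\int_0^\infty\|f(t)\|_p^r\,dt .
\end{equation}

{\rm(b)} If $p>2$, there is a constant $C$, independent of $\nu$, such that for all simple $\xi$
\begin{equation}\label{eq:lmr}
\boxed{\begin{aligned}
\EE\int_0^\infty\|A^{1/2}SC(\xi)(t)\|_p^p\,dt
&\le C\,\EE\int_0^\infty\Big\|\Big(\int_S|\xi(t,z)|^2\,\nu(dz)\Big)^{1/2}\Big\|_p^p\,dt\\
&\quad+C\,\EE\int_0^\infty\int_S[\xi(t,z)]^p\,\nu(dz)\,dt .
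\end{aligned}}
\end{equation}
\end{theorem}

The last term in \eqref{eq:lmr} shows the same gain of $1/p$ over a real interpolation space as the inequality in \cite{BH}. The Gaussian counterpart of (b) is Theorem~\ref{th:gauss}.

Kalton and Lancien \cite{KL} showed that \eqref{eq:dmr} fails for some bounded analytic semigroups on $L^p$, $p\ne2$. Lamberton \cite{Lam} proved it for semigroups that are bounded analytic on $L^2$ and contractive on both $L^1$ and $L^\infty$. Weis \cite{We2} proved it for bounded analytic semigroups on $L^p$ that are positive and contractive for real times. The corresponding results on the $H^\infty$-calculus come from dilation and transference \cite{CRW,Cow,HP,KW}. They extend to semigroups with a positive contractive majorant, and for $p\neq2$ such a majorant is necessary for an isometric dilation \cite{Pel}. Whether contractivity on one $L^p$-space suffices, for maximal regularity or for the calculus, is among the open problems discussed in \cite{Fac}. To our knowledge both questions have remained open. For stochastic convolutions, the calculus is the standard sufficient condition by the theorem of van Neerven, Veraar and Weis \cite{NVW}; see \cite{LNVW} for a recent account.

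We derive Theorem~\ref{th:main} from the next theorem, which is the principal result of the paper. It does not require analyticity.

\begin{theorem}\label{th:general}
Let $1<p<\infty$ and $0\le\beta<\pi/2$, and assume $(C_\beta)$.

{\rm(a)} For all $x_1,\dots,x_N\in E$ and all $\lambda_1,\dots,\lambda_N$ with positive real part,
\begin{equation}\label{eq:R}
\Big\|\Big(\sum_k|(\Re\lambda_k)(\lambda_k+A)^{-1}x_k|^2\Big)^{1/2}\Big\|_p\le C_p\Big\|\Big(\sum_k|x_k|^2\Big)^{1/2}\Big\|_p .
\end{equation}
The constant depends only on $p$. For $p\ge2$ one can take $C_p=p/2$.

{\rm(b)} For $\frac\pi2-\beta<\theta<\pi$, the set $\{z(z-A)^{-1}:\theta\le|\arg z|\le\pi\}$ is $R$-bounded, and
\[
\|m(A)\|\le C\sup_{\Sigma_\theta}|m|,\qquad m\in H^\infty_0(\Sigma_\theta).
\]
The constant depends only on $p$, $\beta$ and $\theta$.
\end{theorem}

Multiplication operators show that the angle $\frac\pi2-\beta$ cannot be lowered. Our last result shows that Theorem~\ref{th:main} needs contractivity on a sector. In particular, positivity cannot be dropped from the theorem of Weis.

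\begin{theorem}\label{th:counter}
Let $1<p<\infty$, $p\neq2$, and $0<\beta<\pi/2$. There is a $C_0$-semigroup $(e^{-tA})_{t\ge0}$ on $L^p(0,1)$ with the following properties.

{\rm(a)} It is bounded and analytic on $\Sigma_\beta$, and $\|e^{-tA}\|\le e^{-t}$ for $t\ge0$.

{\rm(b)} Inequality \eqref{eq:dmr} fails for every $r\in(1,\infty)$.

{\rm(c)} If $p>2$, then \eqref{eq:lmr} fails whenever $\nu(S)=\infty$. The Gaussian inequality \eqref{eq:gmr} below fails for every $r\geq2$, already for a one-dimensional Wiener process.
\end{theorem}

\begin{remark}
The operator in Theorem~\ref{th:counter} is sectorial of angle at most $\frac\pi2-\beta$. By Theorem~\ref{th:general} it has a bounded $H^\infty$-calculus on $\Sigma_\theta$ for every $\theta>\pi/2$. It has none for $\theta<\pi/2$, since that would imply \eqref{eq:dmr}, see \cite{KW}. A gap between these two angles was first found by Kalton \cite{Kal}, and on closed subspaces of $L^p$ in \cite{KLW}. We do not know of an earlier example on $L^p$ itself.
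\end{remark}

Two examples indicate the scope of Theorem~\ref{th:general}.

\begin{example}
On $L^p$, $p\neq2$, a symmetric contraction semigroup satisfies $(C_\beta)$ with $\beta=\frac\pi2-\arcsin|1-\frac2p|$, see \cite{Kri}. So Theorem~\ref{th:general} recovers the optimal angle $\arcsin|1-\frac2p|$ of Carbonaro and Dragi\v cevi\'c \cite{CD}, though not their finer result on the critical sector.
\end{example}

\begin{example}
The space $L^p(\cO;\C^N)$ is isometric to a closed subspace of a scalar $L^p$-space. Hence the theorem applies to systems. A densely defined operator in $L^p(\cO;\C^N)$ such that $I+A$ is onto satisfies $(C_\beta)$ as soon as
\[
\Re\Big(e^{\pm i\beta}\int_\cO|u|^{p-2}\,Au\cdot\bar u\,d\mu\Big)\ge0,\qquad u\in D(A).
\]
Dissipativity conditions of this type for elliptic equations and systems with complex coefficients are studied in \cite{CM}. No kernel bounds and no information on other exponents are needed.
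\end{example}

\section{Proof of Theorem \ref{th:general}}

Unless stated otherwise, constants in this section depend only on $p$. For $\C^N$-valued functions we write
\[
JF=|F|^{p-2}F,\qquad\la F,G\ra=\Re\int_\cO F\cdot\bar G\,d\mu ,
\]
with $JF=0$ where $F=0$. Contractivity enters only through the following lemma.

\begin{lem}\label{lem:acc}
Assume $(C_0)$. Let $c_1,\dots,c_N$ have nonnegative real part, and let $\bA=\operatorname{diag}(A+c_1,\dots,A+c_N)$ act in $E^N$. Then
\begin{equation}\label{eq:acc}
\la JF,\bA F\ra\ge0,\qquad F\in D(A)^N .
\end{equation}
\end{lem}

\begin{proof}
If $\gamma_k$ are independent standard complex Gaussian variables, then $\EE\|\sum_k\gamma_kF^k\|_p^p=\EE|\gamma_1|^p\|F\|_p^p$. Hence a bounded operator on $E$, applied to each coordinate, has the same norm on $E^N$. This is the theorem of Marcinkiewicz and Zygmund. So $\|e^{-t\bA}F\|_p^p\le\|F\|_p^p$, and we differentiate at $t=0$.
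\end{proof}

We start with part (a) for $p\ge2$, which has a short direct proof. By duality and \eqref{eq:sector} below, this case already gives \eqref{eq:dmr} on $E=L^p$ for every $p$.

\begin{proof}[Proof of \eqref{eq:R} for $p\geq2$]
Put $r_k=\Re\lambda_k$ and order the terms so that $r_1\le\dots\le r_N$. Let $y_k=r_k(\lambda_k+A)^{-1}x_k$ and $G_j=(y_1,\dots,y_j)$. Pointwise,
\[
\Re(Ay_k\,\bar y_k)=r_k\big(\Re(x_k\bar y_k)-|y_k|^2\big).
\]
Applying \eqref{eq:acc} to $G_j$, with all $c_k=0$, we get
\[
\sum_{k\le j}r_k\int_\cO|G_j|^{p-2}\big(|x_k||y_k|-|y_k|^2\big)\,d\mu\ge0 .
\]
Multiply by $r_j^{-1}-r_{j+1}^{-1}\geq0$, where $r_{N+1}^{-1}=0$, and sum over $j$. This gives
\[
\sum_k\int_\cO w_k|y_k|^2\,d\mu\le\sum_k\int_\cO w_k|x_k||y_k|\,d\mu,\qquad
w_k=r_k\sum_{j\ge k}(r_j^{-1}-r_{j+1}^{-1})|G_j|^{p-2}.
\]
The weight $w_k$ is a convex combination of the functions $|G_j|^{p-2}$, $j\ge k$. Thus $|G_k|^{p-2}\le w_k\le|G_N|^{p-2}$. Since $|G_k|^p-|G_{k-1}|^p\le\frac p2|G_k|^{p-2}|y_k|^2$, we conclude that
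\[
\frac2p\|G_N\|_p^p\le\int_\cO|G_N|^{p-1}\Big(\sum_k|x_k|^2\Big)^{1/2}d\mu .
\]
H\"older's inequality finishes the proof.
\end{proof}

We now treat all $p\in(1,\infty)$. The key step is an analogue of Burkholder's inequality for martingale transforms, in which steps of the implicit Euler scheme replace conditional expectations. For contractive projections on $L^p$, such an inequality is due to Dor and Odell \cite{DO}. The idea of following a function together with its transform is Burkholder's \cite{Bur}. We use the functions
\[
\varphi(a,t)=(a+t)^{p-2}t^2,\qquad a,t\ge0,\qquad\varphi(0,0)=0,
\]
which are familiar from the theory of the $p$-Laplacian \cite{DE}. The next lemma is proved in Appendix~\ref{app:B}.

\begin{lem}\label{lem:phi}
The function $\varphi(a,\cdot)$ is increasing. For $x,h\in\C^N$, $a,b,s,t\ge0$ and $0\le\kappa\le1$,
\begin{gather}
c\,\varphi(|x|,|h|)\le|x+h|^p-|x|^p-p\Re(Jx\cdot\bar h)\le C\varphi(|x|,|h|),\label{eq:E1}\\
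|J(x+h)-Jx|\,t\le C\big(\varphi(|x|,|h|)+\varphi(|x|,t)\big),\label{eq:E2}\\
\varphi(a,s+t)\le C\big(\varphi(a,s)+\varphi(a,t)\big),\qquad\varphi(a,\kappa t)\le\kappa\,\varphi(a,t),\label{eq:E3}\\
\varphi(a,t)\le C\varphi(b,t)\quad\text{if }|a-b|\le2t.\label{eq:E4}
\end{gather}
\end{lem}

\begin{prop}\label{prop:transform}
There are constants $K\ge12$ and $C$, depending only on $p$, with the following property. Let $\bA$ be as in Lemma~\ref{lem:acc}, and let $s_1,\dots,s_n>0$ satisfy $s_{j+1}\ge Ks_j$. For $f\in E^N$ define
\[
f_0=f,\qquad f_j=(I+s_j\bA)^{-1}f_{j-1},\qquad d_j=f_{j-1}-f_j,\qquad1\le j\le n .
\]
Then for all diagonal $N\times N$ matrices $\eps_j$ of norm at most one,
\[
\Big\|\sum_{j=1}^n\eps_jd_j\Big\|_p\le C\|f\|_p .
\]
\end{prop}

\begin{proof}
\emph{Step 1: algebra.} Put $f_{n+1}=0$, $d_{n+1}=f_n$ and $\eps_{n+1}=0$. Let $\kappa_j=s_j/s_{j+1}$ for $j<n$, and $\kappa_n=0$. Since $d_j=s_j\bA f_j$ for $j\le n$, we have $d_{j+1}\in D(\bA)$ and
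\begin{equation}\label{eq:Ad}
s_j\bA d_{j+1}=d_j-\kappa_jd_{j+1},\qquad1\le j\le n .
\end{equation}
We let $\bA$ act on both factors of $E^N\times E^N$. Inequality \eqref{eq:acc} holds there as well.

Let $\cD$ be the set of maps $\C^N\to\C^N\times\C^N$ of norm at most one that have the form $x\mapsto(\alpha'x,\alpha''x)$ with diagonal $\alpha',\alpha''$. These maps commute with $\bA$. Fix $\delta\in[0,1]$, let $\tau_jx=(x,\delta\eps_jx)$, and put
\[
g_j=\sum_{i>j}\eps_id_i,\qquad F_j=\sum_{i>j}\tau_id_i=(f_j,\delta g_j),\qquad0\le j\le n+1 .
\]
Note that $F_{n+1}=0$, $\tau_j\in2\cD$ and $\tau_{j+1}-\tau_j\in2\delta\cD$. Define sets $\cY_j\subset E^N\times E^N$ and functions $v_j\ge0$ by backward recursion:
\begin{align*}
\cY_{n+1}&=\{\alpha d_{n+1}:\alpha\in\cD\},&\cY_j&=\{\alpha d_j+\kappa_jY':\alpha\in\cD,\ Y'\in\cY_{j+1}\},\\
v_{n+1}&=|d_{n+1}|,&v_j&=|d_j|+\kappa_jv_{j+1}.
\end{align*}
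Each $\cY_j$ is convex and symmetric, and contains $\alpha d_j$ for $\alpha\in\cD$. Every $Y\in\cY_j$ satisfies $|Y|\le v_j$.

Let $W_{n+1}=0$ and $W_j=(\tau_{j+1}-\tau_j)d_j+\kappa_jW_{j+1}$. Then $W_j\in2\delta\cY_j$, and for $1\le j\le n$
\begin{equation}\label{eq:AF}
s_j\bA F_{j+1}=\kappa_j(\tau_{j+1}d_{j+1}+W_{j+1}),\qquad s_j\bA F_j=\tau_jd_j+W_j .
\end{equation}
Indeed, the first identity is trivial for $j=n$. For each $j$ it implies the second, by \eqref{eq:Ad} and $F_j=F_{j+1}+\tau_{j+1}d_{j+1}$. The second identity for $j$ gives the first for $j-1$.

\emph{Step 2: the energy.} Put
\[
\cE(\delta)=\sum_{j=1}^{n+1}\int_\cO\varphi(|F_j|,|d_j|)\,d\mu,\qquad\Phi_j=\int_\cO\varphi(|F_j|,v_j)\,d\mu .
\]
Since $|F_j-F_{j+1}|\le2v_{j+1}$, inequality \eqref{eq:E4} gives
\begin{equation}\label{eq:shift}
\int_\cO\varphi(|F_j|,v_{j+1})\,d\mu\le C\Phi_{j+1}.
\end{equation}
Together with \eqref{eq:E3}, this yields
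\[
\Phi_j\le C_0\int_\cO\varphi(|F_j|,|d_j|)\,d\mu+C_0\kappa_j\Phi_{j+1},\qquad1\le j\le n,
\]
where $C_0\geq1$ depends only on $p$. Also, $\Phi_{n+1}$ is the last term of $\cE(\delta)$. We now fix $K=\max(12,2C_0)$. Summing over $j$, we obtain
\begin{equation}\label{eq:Phi}
\sum_{j=1}^{n+1}\Phi_j\le2C_0\,\cE(\delta).
\end{equation}

\emph{Step 3: the first order terms.} For a martingale, the quantities $\la JF_j,\tau_jd_j\ra$ would vanish. Here we show that the energy controls them. Let
\[
b_j=\sup_{Y\in\cY_j}\la JF_j,Y\ra .
\]
These numbers are finite and nonnegative, and $b_{n+1}=0$. Fix $1\le j\le n$ and $Y=\alpha d_j+\kappa_jY'\in\cY_j$. We test \eqref{eq:acc} on
\[
Z=F_{j+1}-\alpha d_{j+1}\in D(\bA).
\]
By \eqref{eq:Ad} and \eqref{eq:AF},
\[
s_j\bA Z=-Y+\kappa_jY'',\qquad Y''=Y'+\tau_{j+1}d_{j+1}+W_{j+1}+\alpha d_{j+1}\in6\cY_{j+1}.
\]
Therefore
\[
\la JZ,Y\ra\le\kappa_j\la JZ,Y''\ra .
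\]
We have $|Z-F_{j+1}|\le v_{j+1}$ and $|Z-F_j|\le3v_{j+1}$. Hence \eqref{eq:E2}, \eqref{eq:E3} and \eqref{eq:shift} give
\[
|\la JZ-JF_{j+1},Y''\ra|\le C\Phi_{j+1},\qquad|\la JZ-JF_j,Y\ra|\le C(\Phi_j+\Phi_{j+1}).
\]
It follows that $b_j\le6\kappa_jb_{j+1}+C(\Phi_j+\Phi_{j+1})$. As $6\kappa_j\le\frac12$, summation and \eqref{eq:Phi} yield
\begin{equation}\label{eq:b}
\sum_{j=1}^{n+1}b_j\le C\,\cE(\delta).
\end{equation}

\emph{Step 4: comparison of energies.} Apply \eqref{eq:E1} to $F_{j-1}=F_j+\tau_jd_j$. Using $|d_j|\le|\tau_jd_j|\le2|d_j|$ and summing over $j$, we get
\[
c\,\cE(\delta)\le\|F_0\|_p^p-p\sum_{j=1}^n\la JF_j,\tau_jd_j\ra\le C\,\cE(\delta).
\]
On the one hand, $\la JF_j,\tau_jd_j\ra\le2b_j$. On the other hand, \eqref{eq:AF} and \eqref{eq:acc} give
\[
\la JF_j,\tau_jd_j\ra=s_j\la JF_j,\bA F_j\ra-\la JF_j,W_j\ra\ge-2\delta b_j .
\]
In view of \eqref{eq:b}, there is $\delta_0\in(0,1]$, depending only on $p$, such that
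\begin{equation}\label{eq:equiv}
c\,\cE(\delta)\le\|(f,\delta g_0)\|_p^p\le C\,\cE(\delta),\qquad0\le\delta\le\delta_0 .
\end{equation}

If $p\le2$, then $\varphi(a,t)$ is nonincreasing in $a$. Thus $\cE(\delta_0)\le\cE(0)$, and \eqref{eq:equiv} gives $\delta_0^p\|g_0\|_p^p\le C\|f\|_p^p$.

If $p>2$, then $\cE(\delta_0)\le(\delta_0/\delta)^{p-2}\cE(\delta)$ for $0<\delta\le\delta_0$. By \eqref{eq:equiv},
\[
\delta_0^p\|g_0\|_p^p\le C(\delta_0/\delta)^{p-2}\|f\|_p^p+C(\delta/\delta_0)^2\,\delta_0^p\|g_0\|_p^p .
\]
We choose $\delta$ with $C(\delta/\delta_0)^2\le\frac12$ and absorb the last term.
\end{proof}

\begin{coro}\label{cor:res}
In the setting of Proposition~\ref{prop:transform}, let $R_0=I$ and $R_j=(I+s_j\bA)^{-1}$. Then
\[
\Big\|\sum_{j=1}^n\eps_j(R_{j-1}-R_j)f\Big\|_p\le C\|f\|_p .
\]
\end{coro}

\begin{proof}
Fix $j\geq1$ and let $h_i=f_i-R_jf_i$. From $f_{i-1}=(I+s_i\bA)f_i$ we get
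\[
R_jf_{i-1}=\frac{s_i}{s_j}f_i+\Big(1-\frac{s_i}{s_j}\Big)R_jf_i,\qquad\text{hence}\qquad h_{i-1}=d_i+\Big(1-\frac{s_i}{s_j}\Big)h_i .
\]
Iterating for $i=1,\dots,j$ gives $f-R_jf=\sum_{i=1}^na_{ji}d_i$, where $a_{ji}=\prod_{l<i}(1-s_l/s_j)$ for $i\le j$ and $a_{ji}=0$ for $i>j$. This also holds for $j=0$, with $a_{0i}=0$. For fixed $i$, the sequence $(a_{ji})_j$ is nondecreasing and lies in $[0,1]$. So the sum to be estimated equals $\sum_i\eps_i'd_i$, where the matrices $\eps_i'=\sum_j(a_{ji}-a_{j-1,i})\eps_j$ are diagonal and have norm at most one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
(a) We take coordinate projections as multipliers, much as in Bourgain's proof of Stein's inequality \cite{Bou}. Let $r_k$ be the largest integer power of $K$ not exceeding $\Re\lambda_k$, and let $c_k=\lambda_k-r_k$. Let $s_1<\dots<s_n$ be the distinct values of $1/r_k$. Let $\eps_j$ be the projection onto the coordinates $k$ with $s_j\le1/r_k$. For $f=(x_1,\dots,x_N)$, the $k$-th coordinate of $\sum_j\eps_j(R_{j-1}-R_j)f$ is $x_k-r_k(\lambda_k+A)^{-1}x_k$. Since $\Re\lambda_k\le Kr_k$, Corollary~\ref{cor:res} proves \eqref{eq:R}.

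(b) Constants may now depend on $\beta$ and the angles as well. Let $\frac\pi2-\beta<\sigma<\pi$. If $\sigma\le\arg z\le\pi$, then $\lambda=-e^{i\beta}z$ satisfies $|\lambda|\le C\Re\lambda$, and $z(z-A)^{-1}=\lambda(\lambda+e^{i\beta}A)^{-1}$. The lower half-plane is treated in the same way. Part (a) for the operators $e^{\pm i\beta}A$ therefore shows that
\begin{equation}\label{eq:sector}
\{z(z-A)^{-1}:\sigma\le|\arg z|\le\pi\}\quad\text{is $R$-bounded.}
\end{equation}

The rest is a square function argument of the kind used in \cite{CDMY,KW}. Fix $\sigma\in(\frac\pi2-\beta,\theta)$, and let
\[
\psi(z)=(1+z/K)^{-1}-(1+z)^{-1}.
\]
This function belongs to $H_0^\infty(\Sigma_\theta)$ and is positive on $(0,\infty)$. Apply Corollary~\ref{cor:res} with $N=1$, $c_1=0$, $\eps_1=0$ and a geometric sequence $(s_j)$ of ratio $K$. It gives
\begin{equation}\label{eq:uncond}
\Big\|\sum_{j\in\Z}\eps_j\psi(tK^jA)\Big\|\le C
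\end{equation}
for all $t>0$ and all finitely supported scalar sequences with $|\eps_j|\le1$.

Let $m\in H_0^\infty(\Sigma_\theta)$ with $|m|\le1$, and put
\[
M_t=\frac1{2\pi i}\int_{\partial\Sigma_\sigma}m(z)\psi(tz)(z-A)^{-1}\,dz .
\]
The integral of $|\psi(tz)|\,|dz|/|z|$ over $\partial\Sigma_\sigma$ is finite and independent of $t$. By \eqref{eq:sector} and (A2), the family $(M_t)_{t>0}$ is $R$-bounded, with a bound independent of $m$. Moreover, $\int_0^\infty\|M_t\|\,dt/t<\infty$. The number $c_\psi=\int_0^\infty\psi(tz)^3\,dt/t$ is positive and does not depend on $z\in\Sigma_\theta$. Fubini's theorem gives
\[
c_\psi\,m(A)=\int_0^\infty\psi(tA)M_t\psi(tA)\,\frac{dt}t=\int_1^K\sum_{j\in\Z}\psi(tK^jA)M_{tK^j}\psi(tK^jA)\,\frac{dt}t,
\]
with absolute convergence in operator norm.

Fix $t$, write $\psi_j=\psi(tK^jA)$, and let $\epsilon_j$ be independent random signs. For $x\in E$ and $j,i$ in a finite set, we use \eqref{eq:uncond}, the $R$-boundedness of $(M_t)$, and \eqref{eq:uncond} again:
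\begin{align*}
\Big\|\sum_j\psi_jM_{tK^j}\psi_jx\Big\|_p
&=\Big\|\EE\Big(\sum_j\epsilon_j\psi_j\Big)\Big(\sum_i\epsilon_iM_{tK^i}\psi_ix\Big)\Big\|_p\\
&\le C\,\EE\Big\|\sum_i\epsilon_iM_{tK^i}\psi_ix\Big\|_p
\le C\,\EE\Big\|\sum_i\epsilon_i\psi_ix\Big\|_p\le C\|x\|_p .
\end{align*}
Hence $\|m(A)\|\le C$.
\end{proof}

\section{Stochastic convolution with a cylindrical Wiener process}

Let $W$ be a cylindrical Wiener process on a separable real Hilbert space $H$.

\begin{theorem}\label{th:gauss}
Let $p\ge2$ and $2<r<\infty$, and assume $(C_\beta)$ for some $\beta>0$. There is a constant $C$ such that, for all adapted step processes $G$ with values in $E\otimes H$,
\begin{equation}\label{eq:gmr}
\EE\int_0^\infty\Big\|A^{1/2}\int_0^te^{-(t-s)A}G(s)\,dW(s)\Big\|_p^r\,dt\le C\,\EE\int_0^\infty\|G(t)\|_{L^p(\cO;H)}^r\,dt .
\end{equation}
\end{theorem}

\begin{proof}
The theorem of van Neerven, Veraar and Weis \cite[Theorem 1.1 and the paragraph after Theorem 1.2]{NVW} gives \eqref{eq:gmr}, for these $p$ and $r$, for every injective sectorial operator on a closed subspace of $L^p$ that has a bounded $H^\infty$-calculus of angle less than $\pi/2$.

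Since $E$ is reflexive, $E=\ker A\oplus E_0$, where $E_0$ is the closure of the range of $A$. The part of $A$ in $E_0$ is injective and satisfies $(C_\beta)$. By Theorem~\ref{th:general}, it has the required calculus. Let $\Pi$ be the projection onto $E_0$ along $\ker A$. The left side of \eqref{eq:gmr} does not change when $G$ is replaced by $\Pi G$. Finally, $\Pi$ is bounded for the norm of $L^p(\cO;H)$, by the proof of Lemma~\ref{lem:acc}.
\end{proof}

\section{Proof of Theorem \ref{th:main}}

Part (a) follows from \eqref{eq:sector}, with $\sigma<\pi/2$, and the characterisation (A3).

Part (b) follows from Theorem~\ref{th:gauss} by a standard argument; compare \cite{KK,Dir}. Kunita's inequality \cite[Theorem 4.4.23]{App} states that, for scalar predictable $h$ and $p\ge2$,
\[
\EE\Big|\int_0^t\!\int_Sh\,d\tilde\eta\Big|^p\le C_p\,\EE\Big(\int_0^t\!\int_S|h|^2\,d\nu\,ds\Big)^{p/2}+C_p\,\EE\int_0^t\!\int_S|h|^p\,d\nu\,ds .
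\]
Fix $t$, and apply this at almost every point of $\cO$ to $h(s,z)=A^{1/2}e^{-(t-s)A}\xi(s,z)$. Then integrate over $\cO$ and over $t>0$. By Fubini's theorem, the second term on the right gives the last term of \eqref{eq:lmr}. The first gives a multiple of the expectation of
\[
I=\int_0^\infty\Big\|\Big(\int_0^t\int_S|A^{1/2}e^{-(t-s)A}\xi(s,z)|^2\,\nu(dz)\,ds\Big)^{1/2}\Big\|_p^p\,dt .
\]
For fixed $\omega$, regard $G(s)=\xi(s,\cdot)$ as a deterministic step function with values in $E\otimes H$, where $H$ is a finite-dimensional subspace of $L^2(S,\nu)$. By the scalar It\^o isometry and Jensen's inequality, $I$ is at most the left side of \eqref{eq:gmr} with $r=p$. The constant in \eqref{eq:gmr} for $H=\ell^2$ serves for all such $H$. This gives the first term on the right of \eqref{eq:lmr}. \qed

\section{Proof of Theorem \ref{th:counter}}

Until the last paragraph of this section we assume $p>2$. We first construct a contraction that has a spectral gap on $L^p$ but none on $L^2$. We then take independent copies of it at different time scales. Sums of many independent copies are governed by the $L^2$-norm, as in Rosenthal's work \cite{Ros}.

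Let $0<a<1$ and $M\ge2$. Let $\cX=\{0\}\cup\{(k,\pm):k\ge1\}$ carry the probability measure that gives mass $\frac12M^{-2k}$ to each of the points $(k,\pm)$. Denote by $Pf$ the mean of $f$. For $f\in L^p(\cX)$ put
\[
x_k=\tfrac12\big(f(k,+)-f(k,-)\big),\qquad v_k=(1-a)\sum_{l\ge1}a^{l-1}M^{-l}x_{k+l},
\]
and define $Uf(k,\pm)=\pm v_k$ and $Uf(0)=0$. Then $PU=UP=0$. We have $\sum_kM^{-2k}|x_k|^p\le\|f\|_p^p$, so Minkowski's inequality gives
\begin{equation}\label{eq:U}
\|Uf\|_p\le M^{2/p-1}\|f\|_p .
\end{equation}

\begin{lem}\label{lem:Q}
There is $a\in(0,1)$ such that, for all sufficiently large $M$, the operator $Q=P+U$ is a contraction on $L^p(\cX)$.
\end{lem}

\begin{proof}
Let $\gamma=\min(p,3)>2$. For $h,x\in\C$ put
\begin{gather*}
B(h)=|1+h|^p-1-p\Re h,\qquad q(h)=\tfrac p2\big(|h|^2+(p-2)(\Re h)^2\big),\\
\rho(h)=|h|^\gamma+|h|^p,\qquad\Psi(x)=\inf_{h\in\C}\tfrac12\big(B(h+x)+B(h-x)\big).
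\end{gather*}
Thus $q$ is the quadratic part of $B$ at zero. By Taylor's formula and \eqref{eq:E1},
\begin{equation}\label{eq:B}
|B(h)-q(h)|\le C_1\rho(h),\qquad B(h)\ge c(|h|^2+|h|^p).
\end{equation}
We claim that, for some $\eps\in(0,1)$ and some $C_2$,
\begin{equation}\label{eq:Psi}
\Psi(x)\ge\eps\big(q(x)+\rho(x)\big),\qquad\Psi(x)\ge q(x)-C_2\rho(x).
\end{equation}
The first bound follows from \eqref{eq:B}, because one of $|h\pm x|$ is at least $|x|$. For the second, fix $L$ with $cL^2|x|^2\ge q(x)$ for all $x$. If $|h|>L|x|$, the average of $B(h\pm x)$ is at least $c|h|^2\ge q(x)$. If $|h|\le L|x|$, it is at least $q(h)+q(x)-C_1\rho((L+1)x)$, by the parallelogram law for $q$. This proves \eqref{eq:Psi}.

Choose $a\in(0,1)$ with $a^3\ge1-\eps$. Then there is $C_3$ such that
\begin{equation}\label{eq:star}
q(x)-\Psi(x)+\eps\rho(x)\le a\,q(v-x)+C_3\rho(v),\qquad v,x\in\C .
\end{equation}
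Indeed, suppose that $q(v)\le(1-a)^2q(x)$. Since $\sqrt q$ is a norm, $a\,q(v-x)\ge a^3q(x)\ge(1-\eps)q(x)$, and the first bound in \eqref{eq:Psi} gives \eqref{eq:star}. Otherwise $|x|\le C|v|$, and the second bound gives \eqref{eq:star}.

Let $\Lambda=C_1+C_3+1$, and take $M$ so large that $\Lambda M^{2-\gamma}\le\eps$. Put
\[
V(v)=\frac{q(v)}{1-a}+\Lambda\rho(v).
\]
For $v'=av+(1-a)x$ we have $\rho(v')\le\rho(v)+\rho(x)$ and
\[
\frac{q(v')}{1-a}+q(v)=\frac{q(v)}{1-a}+q(x)-a\,q(v-x).
\]
Also $\Lambda M^2\rho(v'/M)\le\eps\rho(v')$. Using \eqref{eq:B} and then \eqref{eq:star}, we obtain
\begin{equation}\label{eq:local}
\begin{aligned}
&M^2V(v'/M)+\tfrac12\big(B(v)+B(-v)\big)\\
&\qquad\le\frac{q(v)}{1-a}+q(x)-a\,q(v-x)+(C_1+1)\rho(v)+\eps\rho(x)\le V(v)+\Psi(x).
\end{aligned}
\end{equation}

By density and homogeneity, it suffices to estimate $Qf$ when $Pf=1$ and $f$ is constant outside a finite set. Then $x_k=v_k=0$ for large $k$, and $v_{k-1}=(av_k+(1-a)x_k)/M$ for $k\geq1$. Apply \eqref{eq:local} to $(v_k,x_k)$, multiply by $M^{-2k}$, and sum over $k\ge1$. The terms with $V$ telescope, and $V(v_0)\ge0$. Since $Uf$ and $f-1$ have mean zero, we get
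\[
\|Qf\|_p^p-1=\int_\cX B(Uf)\le\sum_{k\ge1}M^{-2k}\Psi(x_k)\le\int_\cX B(f-1)=\|f\|_p^p-1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:counter}]
(a) Fix $a$ and $M$ as in Lemma~\ref{lem:Q}, with $M^{2/p-1}\le\frac12\cos\beta$. Let $A_0=I-Q$. Then $\|e^{-tA_0}\|\le1$ for $t\ge0$, and
\[
e^{-zA_0}=P+e^{-z}(e^{zU}-P).
\]
By \eqref{eq:U}, for $|\arg z|\le\beta$,
\begin{equation}\label{eq:A0}
\|e^{-zA_0}\|\le\min\big(e^{2|z|},\,1+2e^{-\frac12|z|\cos\beta}\big).
\end{equation}
The product $\cX^\N$ is a standard nonatomic probability space, so $L^p(\cX^\N)$ can be identified with $L^p(0,1)$. Let $A_j$ denote $A_0$ acting in the $j$-th variable, $j\geq1$. It vanishes on functions that do not depend on that variable. On functions of finitely many variables we define
\[
T(z)=e^{-z}\prod_{j\ge1}e^{-z2^jA_j}.
\]
By Fubini's theorem, $\|T(t)\|\le e^{-t}$ for $t\geq0$. By \eqref{eq:A0}, for $z\in\Sigma_\beta$,
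\[
\log\|T(z)\|\le2\sum_{j\ge1}\min\big(2^j|z|,\,e^{-2^{j-1}|z|\cos\beta}\big)\le C_\beta .
\]
So $T$ extends to a bounded analytic $C_0$-semigroup on $L^p(\cX^\N)$. Its generator $-A$ satisfies $A=I+\sum_j2^jA_j$ on functions of finitely many variables. This proves (a).

(b) The functions $e_k=M^k(1_{(k,+)}-1_{(k,-)})$, $k\geq1$, have mean zero and are orthonormal in $L^2(\cX)$. We identify their closed span in $L^2$ with $\ell^2$, and their linear span with $c_{00}$. On $c_{00}$ we have $A_0=I-U$, where
\[
(Uy)_k=(1-a)\sum_{l\ge1}a^{l-1}y_{k+l}.
\]
Each space $\operatorname{span}(e_1,\dots,e_n)$ is invariant under $U$, and $U$ is nilpotent on it. As an average of shifts, $U$ extends to a contraction on $\ell^2$. For $|\zeta|<1$, the vector $(\zeta^k)_{k\ge1}\in\ell^2$ is an eigenvector of $A_0$ with eigenvalue $w(\zeta)=(1-\zeta)/(1-a\zeta)$, and $\Re w(\zeta)>0$. On the unit circle,
\[
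\Re w(\zeta)=\frac{(1+a)|1-\zeta|^2}{2|1-a\zeta|^2}.
\]
Letting $\zeta\to1$ along the circle, we see by continuity that
\begin{equation}\label{eq:w}
\sup_{|\zeta|<1}\frac{|w(\zeta)|}{\Re w(\zeta)}=\infty .
\end{equation}

For $y\in c_{00}$, let $y^{(j)}$ be $y$ as a function of the $j$-th variable. Then $Ay^{(j)}=((I+2^jA_0)y)^{(j)}$. Since $y$ is bounded, the law of large numbers gives
\begin{equation}\label{eq:lln}
n^{-1/2}\Big\|\Big(\sum_{j\le n}|y^{(j)}|^2\Big)^{1/2}\Big\|_p\longrightarrow\|y\|_2 .
\end{equation}

Suppose that \eqref{eq:dmr} holds for some $r$. By (A3), the set $\{\lambda(\lambda+A)^{-1}:\Re\lambda>0\}$ is $R$-bounded. Fix $\lambda$, and apply the resolvent with parameter $2^j\lambda$ to $y^{(j)}$. As the $L^2$-norm is dominated by the $L^p$-norm,
\[
\Big(\sum_{j\le n}\|\lambda(\lambda+2^{-j}+A_0)^{-1}y\|_2^2\Big)^{1/2}\le C\Big\|\Big(\sum_{j\le n}|y^{(j)}|^2\Big)^{1/2}\Big\|_p .
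\]
Divide by $\sqrt n$ and let $n\to\infty$. By \eqref{eq:lln}, $\|\lambda(\lambda+A_0)^{-1}y\|_2\le C\|y\|_2$ for all $\Re\lambda>0$ and $y\in c_{00}$. This extends to $y\in\ell^2$ by density. Taking $y=(\zeta^k)$ and $\lambda=\overline{w(\zeta)}$ gives $|w(\zeta)|\le2C\Re w(\zeta)$, which contradicts \eqref{eq:w}.

(c) Suppose that \eqref{eq:lmr} holds and that $\nu(S)=\infty$. For $f\in D(A)$ and a set $S_0$ with $0<\nu(S_0)<\infty$, take $\xi=\nu(S_0)^{-1/2}1_{(0,1]}1_{S_0}f$. The right side of \eqref{eq:lmr} equals $C\|f\|_p^p+C\nu(S_0)^{1-p/2}[f]^p$. We bound the left side from below by keeping only $t\in(\frac12,1)$, using Jensen's inequality, and then the It\^o isometry in $L^2(\cX^\N)$. Letting $\nu(S_0)\to\infty$, we get
\begin{equation}\label{eq:sq}
\int_0^{1/2}\|A^{1/2}e^{-tA}f\|_2^2\,dt\le C\|f\|_p^2 .
\end{equation}
The same bound follows from \eqref{eq:gmr} with $H=\R$ and $G=1_{(0,1]}f$.

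Take $f=\sum_{j\le n}y^{(j)}$ with $y\in c_{00}$. By orthogonality and a change of variables, the left side of \eqref{eq:sq} is
\[
\sum_{j\le n}\int_0^{2^{j-1}}\big\|(2^{-j}+A_0)^{1/2}e^{-t(2^{-j}+A_0)}y\big\|_2^2\,dt .
\]
The variables $y^{(j)}$ are independent and symmetric. Hence Khintchine's inequality and \eqref{eq:lln} give $\limsup_nn^{-1}\|f\|_p^2\le C\|y\|_2^2$. Dividing \eqref{eq:sq} by $n$ and using Fatou's lemma, we obtain
\[
\int_0^\infty\|A_0^{1/2}e^{-tA_0}y\|_2^2\,dt\le C\|y\|_2^2 .
\]
The operator $A_0^{1/2}=(I-U)^{1/2}$ is bounded on $\ell^2$, being given by the binomial series. So the last inequality extends to $\ell^2$, again by Fatou's lemma. For $y=(\zeta^k)$ it reads $|w(\zeta)|\le2C\Re w(\zeta)$, and this contradicts \eqref{eq:w}.

Finally, for $1<p<2$ we take the adjoint of the semigroup constructed for the conjugate exponent. Property (a) passes to the adjoint. So does (b), by (A2) and (A3).
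\end{proof}

\appendix

\section{$R$-boundedness and the $H^\infty$-calculus}\label{app:A}

We recall the standard facts used above; see \cite{Haa,HNVW}. As before, $E$ is a closed subspace of $L^p$, $1<p<\infty$.

\smallskip
(A1) Suppose that $z(z-A)^{-1}$ exists and is uniformly bounded for $\sigma\le|\arg z|\le\pi$. For $\sigma<\theta<\pi$ and $m\in H_0^\infty(\Sigma_\theta)$, one sets
\[
m(A)=\frac1{2\pi i}\int_{\partial\Sigma_\sigma}m(z)(z-A)^{-1}\,dz ,
\]
with the contour oriented counterclockwise. The map $m\mapsto m(A)$ is multiplicative, and for rational functions it agrees with the usual definition. One says that $A$ has a bounded $H^\infty$-calculus on $\Sigma_\theta$ if $\|m(A)\|\le C\sup_{\Sigma_\theta}|m|$ for all such $m$.

\smallskip
(A2) A set $\mathcal T$ of bounded operators on $E$ is $R$-bounded if
\[
\EE\Big\|\sum_k\epsilon_kT_kx_k\Big\|_p\le C\,\EE\Big\|\sum_k\epsilon_kx_k\Big\|_p
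\]
for all finite families $T_k\in\mathcal T$ and $x_k\in E$, where the $\epsilon_k$ are independent random signs. By the inequalities of Khintchine and Kahane, this is equivalent to
\[
\Big\|\Big(\sum_k|T_kx_k|^2\Big)^{1/2}\Big\|_p\le C'\Big\|\Big(\sum_k|x_k|^2\Big)^{1/2}\Big\|_p .
\]
Integrals of $\mathcal T$-valued functions against complex measures of total variation at most one again form an $R$-bounded set, with a comparable constant. If $E=L^p$, then $\mathcal T$ is $R$-bounded if and only if the set of its adjoints is.

\smallskip
(A3) Let $-A$ generate a bounded analytic semigroup on a UMD space, for instance on $E$, and let $1<r<\infty$. By the theorem of Weis \cite[Theorem 4.2]{We1}, inequality \eqref{eq:dmr} holds if and only if $\{\lambda(\lambda+A)^{-1}:\Re\lambda>0\}$ is $R$-bounded.

\section{Proof of Lemma \ref{lem:phi}}\label{app:B}

The function $t\mapsto\varphi(a,t)/t$ is increasing, since its derivative is $(a+t)^{p-3}(a+(p-1)t)$. This gives the monotonicity of $\varphi(a,\cdot)$, the second inequality in \eqref{eq:E3}, and
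\begin{equation}\label{eq:young}
(a+s)^{p-2}s\,t\le\max\big(\varphi(a,s),\varphi(a,t)\big).
\end{equation}
The first inequality in \eqref{eq:E3} follows from $\varphi(a,2t)\le2^{\max(p,2)}\varphi(a,t)$. If $|a-b|\le2t$, then $a+t$ and $b+t$ differ by a factor of at most $3$, which proves \eqref{eq:E4}.

Next we show that, for $h\ne0$,
\begin{equation}\label{eq:int}
c(|x|+|h|)^{p-2}\le\int_0^1(1-s)|x+sh|^{p-2}\,ds\le\int_0^1|x+sh|^{p-2}\,ds\le C(|x|+|h|)^{p-2}.
\end{equation}
By homogeneity we may assume $|x|+|h|=1$, so that $|x+sh|\le1$. If $|h|\le\frac14$, then $|x+sh|\ge\frac12$. Otherwise $|x+sh|\ge\frac14|s-s_0|$ with $s_0=|x|/|h|\in[0,3]$. Since $p-2>-1$, both cases give \eqref{eq:int}.

The real Hessian of $|x|^p$ at $x\ne0$ has the eigenvalues $p|x|^{p-2}$ and $p(p-1)|x|^{p-2}$, and the gradient $pJx$ is absolutely continuous along segments. Taylor's formula and \eqref{eq:int} therefore give \eqref{eq:E1}, as well as
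\[
|J(x+h)-Jx|\le C(|x|+|h|)^{p-2}|h| .
\]
Together with \eqref{eq:young}, this proves \eqref{eq:E2}. \qed

\end{document}
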